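\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title{Scissors congruence and general position for pairs of simplices}
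\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

In this paper, we prove a general position theorem for the scissors
congruence groups of pairs of simplices in projective space. These groups
were introduced by Beilinson, MacPherson and Schechtman \cite{BMS} and by
Beilinson, Goncharov, Schechtman and Varchenko \cite{BGSV}, \cite{BVGS}.
Throughout, $F$ is an infinite field, of any characteristic.

We start with the definitions. A simplex in $\PP^n$ is a sequence
$L=(L_0,\dots,L_n)$ of hyperplanes defined over $F$; it is degenerate if they
have a point in common. The faces of a sequence of hyperplanes are the
non-empty intersections of one or more of them. Two sequences form an
\emph{admissible} pair if they have no face in common. They form a
\emph{generic} pair if each face of the first meets each face of the second
in the expected dimension. For two non-degenerate simplices, this says that
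the $2n+2$ hyperplanes are in general position.

For $n>0$, the abelian group $A_n$ is generated by the admissible pairs of
simplices $(L;M)$ in $\PP^n$, with the following relations:
\begin{enumerate}
\item $(L;M)=0$ if $L$ or $M$ is degenerate;
\item $(L;M)$ is antisymmetric in the $L_i$ and in the $M_j$;
\item if $(L_0,\dots,L_{n+1})$ and $M$ form an admissible pair, then
$$
\sum_{i=0}^{n+1} (-1)^i (L_0,\dots,\widehat{L_i},\dots,L_{n+1};M) = 0 ,
$$
and likewise with $L$ and $M$ exchanged (additivity);
\item $(gL;gM)=(L;M)$ for $g\in\GL_{n+1}(F)$.
\end{enumerate}
One puts $A_0=\Z$, and the cross-ratio identifies $A_1$ with $F^\times$. The
relations are modelled on those satisfied by Aomoto's polylogarithm
\cite{Aomoto}, the integral of the logarithmic $n$-form with poles on $L$
over a chain bounded by $M$. The pair which gives the classical polylogarithm
$\operatorname{Li}_n$ is admissible, but for $n>1$ it is far from generic.

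Let $A_n^\gen$ be the group obtained on replacing ``admissible'' by
``generic'', both in the generators and in the relations. Our main result is
the following.

\begin{theorem} \label{main}
For all $n$, the natural map $A_n^\gen\to A_n$ is an isomorphism.
\end{theorem}

Thus, every admissible pair is scissors congruent to an integral combination
of generic pairs, and every relation among generic pairs can be derived
without leaving the generic pairs.

The interest of this comes from the proposal of \cite{BMS} and \cite{BGSV}
that $A=\bigoplus A_n$ should be the Hopf algebra of mixed Tate motives over
$F$. The product is to be given by cutting prisms into simplices. For the
coproduct $\nu=\sum\nu_k$, where $\nu_k:A_n\to A_k\otimes A_{n-k}$, these
authors found the formula
\begin{equation} \label{coproduct}
\nu_k(L;M) = \sum_{I,J} \eps(I)\eps(J)\,
(M_{\bar J}\mid L_0,L_I;M_0,M_J) \otimes
(L_I\mid L_0,L_{\bar I};M_0,M_{\bar J}) .
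\end{equation}
Here, $I$ and $J$ run over the $k$-element subsets of $\{1,\dots,n\}$, a bar
denotes the complement, $\eps(I)$ is the sign of the shuffle $(I,\bar I)$,
and $(L_I\mid\dots)$ is the pair cut out on $\bigcap_{i\in I}L_i$. (The order
of the two factors, and a sign depending on $k$ and $n$, vary in the
literature.) The formula only makes sense for generic pairs, and the problem
of extending it to $A$ goes back to these papers. It is not even evident that
it is well defined on the subgroup of $A_n$ generated by the generic pairs,
since a relation among these might pass through non-generic ones. Theorem
\ref{main} removes both difficulties.

\begin{theorem} \label{Hopf}
There is a unique homomorphism $\nu:A\to A\otimes A$ which is given by
\eqref{coproduct} on generic pairs of non-degenerate simplices. With this
coproduct and the prism product, $A$ is a commutative graded Hopf algebra
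over $\Z$.
\end{theorem}

Theorem \ref{main} also has a consequence for periods. If $F\subset\C$, an
admissible pair has a framed mixed Hodge structure, and this defines a
homomorphism on $A_n$ (\cite{Goncharov:periods}, Section 5). For a generic
pair, it is $H^n(\PP^n\setminus L,M\setminus L)$, while in general one must
first blow up. We see that all of these framed structures, that of
$\operatorname{Li}_n$ included, are equivalent to integral combinations of
ones over the same field for which no blowing up is needed.

The group $A_2$ is analysed in detail in \cite{BGSV}. Goncharov
\cite{Goncharov:trilog} and Zhao \cite{Zhao:Hopf}, \cite{Zhao:three} have
studied the generic part of $A$ and the group $A_3$; see also the remarks on
non-generic pairs in Section 2.1 of \cite{Goncharov:Grassmannian}. C.~Dupont
\cite{Dupont} has computed the weight-graded pieces of the motives of a large
class of non-generic configurations. Pairs of simplices also occur, as
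generators of the tensor square of the Steinberg module, in the work of
Galatius, Kupers and Randal-Williams \cite{GKRW}, of Charlton, Radchenko and
Rudenko \cite{CRR}, and of Kupers, Rudenko and Sierra \cite{KRS}, who
construct a Lie coalgebra of polylogarithms from the rational homology of the
general linear groups.

Our proof follows the method of J.~Dupont \cite{JDupont}, who expressed the
classical scissors congruence groups in terms of flag complexes. We identify
$A_n$ and $A_n^\gen$ with equivariant homology groups of two complexes of
pairs of flags, and compare these using theorems of Nesterenko and Suslin
\cite{NS} and of Reeder \cite{Reeder}. This takes up Sections 1 and 2. In
Section 3, we construct the coproduct and the product. Since a prism is not
generic, their compatibility needs a further argument, given in Section 4.

We do not obtain a closed formula for the coproduct of a non-generic pair,
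and we do not address the conjecture of \cite{BGSV} relating the cohomology
of $A$ to algebraic $K$-theory.

\section{Pairs of simplices and pairs of flags}

In this section, we realize $A_n$ and $A_n^\gen$ as the coinvariants of two
submodules of the tensor square of the Steinberg module. We write
$\PP^n=\PP(E)$, where $\dim E=n+1$, and put $G=\GL(E)$.

\subsection{The Steinberg module}
Let $T$ be the poset of proper non-zero subspaces of $E$, and let $C(T)$ be
its augmented chain complex. We grade it by the number of members of a flag,
so that it lies in degrees $0,\dots,n$. By the Solomon--Tits theorem, its
only homology is the group $\St(E)$ of cycles of degree $n$. If
$\dim E\le1$, we put $\St(E)=\Z$. A basis of $E$ determines the cycle
$$
[v_0,\dots,v_n] = \sum_{w\in S_{n+1}} \sgn(w) \bigl( \Span(v_{w(0)})
\subset\dots\subset \Span(v_{w(0)},\dots,v_{w(n-1)}) \bigr) ,
$$
and we set this symbol equal to zero if the $v_i$ are dependent. These cycles
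generate $\St(E)$, and
$$
\sum_{i=0}^{n+1}(-1)^i[v_0,\dots,\widehat{v_i},\dots,v_{n+1}]=0
$$
for any non-zero vectors $v_0,\dots,v_{n+1}$ \cite{LS}.

Taking annihilators gives an isomorphism $\St(E^*)\cong\St(E)$, whose sign we
fix so that a basis corresponds to its dual basis. A non-degenerate simplex
$L$ therefore has a class $[L]\in\St(E)$, which may be computed from its
facets or from its vertices, and which is additive in both descriptions.

\subsection{Products and residues}
Concatenation of bases defines a product
$\St(U)\otimes\St(U')\to\St(U\oplus U')$. If $X\subset U$ is a subspace,
projection onto the flags containing $X$ defines the residue
$$
\res_X : \St(U) \to \St(X)\otimes\St(U/X) .
$$
It sends $[u_1,\dots,u_m]$ to $\eps(I)[u_I]\otimes[u_{\bar I}]$ if
$X=\Span(u_I)$ for some subset $I$, and to zero otherwise. We use this
formula for $X=0$ and $X=U$ as well. It shows that $\res_X(\om\om')$ vanishes
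unless $X=X_1\oplus X_2$, with $X_1\subset U$ and $X_2\subset U'$, and that
in this case
\begin{equation} \label{Mackey}
\res_X(\om\om') = (-1)^{\dim(U/X_1)\dim X_2}\,
\res_{X_1}(\om)\cdot\res_{X_2}(\om') ,
\end{equation}
the product on the right being taken factor by factor.

\subsection{Tuples in general position}
Two subspaces $X$ and $Y$ are transverse if $X\cap Y=0$ or $X+Y=E$. We treat
two cases at once: the word \emph{related} means ``distinct'' in the
admissible case, and ``transverse'' in the generic case. Both relations are
preserved on taking annihilators.

If $S\subset T$ is finite, let $T^S$ be the poset of elements of $T$ related
to every member of $S$. The faces of a tuple of points of $\PP(E)$ are the
elements of $T$ spanned by its subtuples. For $X\in T^S\cup\{E\}$, let
$N^S(X)$ be the augmented chain complex spanned by the tuples of points of
$\PP(X)$ all of whose faces lie in $T^S$, graded by the length of the tuple.

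\begin{lemma} \label{cone}
The complex $N^S(X)$ is acyclic.
\end{lemma}
\begin{proof}
Given a cycle, let $X'$ run over the spans of its subtuples, including $0$,
and let $Y$ run over $S$. Since $F$ is infinite, there is a non-zero vector
$w\in X$ lying in none of those subspaces $X\cap(X'+Y)$ which are proper in
$X$. We check that each subspace $X'+Fw$ other than $E$ is related to each
$Y$. The cone on the cycle with vertex $w$ then lies in $N^S(X)$.

In the admissible case, $X'+Fw=Y$ would make $Y$ a proper subspace of $X$
containing $w$. In the generic case, there is nothing to prove if $X\cap Y=0$
or $X'+Y=E$. Otherwise, $X+Y=E$ and $X'\cap Y=0$, and $X$ is not contained in
$X'+Y$. Hence $w\notin X'+Y$, and $(X'+Fw)\cap Y=0$.
\end{proof}

Barycentric subdivision, followed by the passage to spans, gives a chain map
\begin{equation} \label{beta}
\beta(v_1,\dots,v_p) = \sum_{w\in S_p} \sgn(w) \bigl( \Span(v_{w(1)})
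\subset\dots\subset \Span(v_{w(1)},\dots,v_{w(p)}) \bigr) ,
\end{equation}
in which flags with a repeated member are set to zero. It carries the
subcomplex of $N^S(E)$ consisting of the tuples which do not span $E$ to
$C(T^S)$. This map is a quasi-isomorphism, by the homological form of
Quillen's Theorem A \cite{Quillen}: the tuples whose span is contained in a
given $X\in T^S$ form the acyclic complex $N^S(X)$. Working in $E^*$, we
obtain the same statements for tuples of hyperplanes.

\subsection{The complex of related flags}
Let $D\subset C(T)\otimes C(T)$ be the subcomplex spanned by the pairs of
flags $\Psi\otimes\Phi$ such that each member of $\Psi$ is related to each
member of $\Phi$. It lies in degrees at most $2n$, and we put
$$
\CP = H_{2n}(D) = D\cap\bigl(\St(E)\otimes\St(E)\bigr) .
$$
When the two cases must be distinguished, we write $D^\gen\subset D$ and
$\CP^\gen\subset\CP$.

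\begin{proposition} \label{presentation}
In both cases, the complex $D$ has no homology in degrees below $2n$. The
group $\CP$ has a presentation whose generators are the elements
$[L]\otimes[M]$, for admissible (respectively generic) pairs of
non-degenerate simplices, and whose relations are additivity in $L$ and in
$M$, with the degenerate terms omitted. Each of the two additivity relations
may be taken either for facets or for vertices. In particular,
$$
A_n \cong H_0(G,\CP) \quad\text{and}\quad A_n^\gen \cong H_0(G,\CP^\gen) .
$$
\end{proposition}
\begin{proof}
For each of the two variables, choose whether to use points or hyperplanes.
Let $N$ be the double complex spanned by the pairs of tuples such that each
face of the first is related to each face of the second. Let $N'$ and $N''$
be the subcomplexes in which the first, respectively the second, tuple does
not span $E$ (or $E^*$). Applying Lemma \ref{cone} to one variable while the
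other is held fixed, we see that $N$, $N'$ and $N''$ are acyclic. The exact
sequence
$$
0 \to N'\cap N'' \to N'\oplus N'' \to N \to N/(N'+N'') \to 0
$$
now gives
$$
H_{i+2}\bigl(N/(N'+N'')\bigr) \cong H_i(N'\cap N'') .
$$
The map $\beta\otimes\beta:N'\cap N''\to D$ is a quasi-isomorphism, as one
sees by applying $\beta$ to one variable at a time.

The complex $N/(N'+N'')$ begins in degree $2n+2$, and its homology in this
degree is the group with the stated presentation. The resulting isomorphism
with $H_{2n}(D)$ takes $L\otimes M$ to $\pm\beta\p L\otimes\beta\p M$, which
is $[L]\otimes[M]$ up to a sign depending only on $n$ and on our two choices.
Antisymmetry holds in $\CP$, so it follows from the other relations.
\end{proof}

If $\om\otimes\sigma\in\CP$, we denote its class in $A_n$ by
$\<\om,\sigma\>$. The proposition has a consequence which we use repeatedly:
\emph{a linear relation among admissible pairs which holds in
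$\St(E)\otimes\St(E)$ also holds in $A_n$.}

\section{The general position theorem}

In this section, we prove Theorem \ref{main}, by showing that $D$ and
$D^\gen$ have the same equivariant homology. If $C$ is a complex of
$\Gamma$-modules, we denote its hyperhomology by $H_*(\Gamma,C)$.

\subsection{Triangular groups}
We need the following theorem of Nesterenko and Suslin (\cite{NS}, Theorem
1.11). Let $G_1\subset\GL(V_1)$ and $G_2\subset\GL(V_2)$ be subgroups, at
least one of which contains the scalars, and let $W\subset\Hom(V_2,V_1)$ be a
linear subspace stable under both. Then, $F$ being infinite, the inclusion
$G_1\times G_2\subset(G_1\times G_2)\ltimes W$ is an isomorphism on integral
homology.

Let $E=\bigoplus E_a$ be a decomposition indexed by a finite poset. We call
$$
\Gamma = \Bigl\{ g\in G \Bigm| gE_b\subset\bigoplus_{a\le b}E_a
\text{ for all $b$} \Bigr\}
$$
a triangular group, with diagonal $\Lambda=\prod\GL(E_a)$. It is the
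semidirect product of $\Lambda$ and a normal unipotent subgroup $U$.

\begin{lemma} \label{triangular}
If $R$ is a $\Lambda$-module on which the centre $Z$ of $\Lambda$ acts
trivially, then $H_*(\Lambda,R)\to H_*(\Gamma,R)$ is an isomorphism.
\end{lemma}
\begin{proof}
Let $a$ be a minimal index, and apply the theorem just quoted with
$V_1=E_a$, $G_1=F^\times$ and $W=\bigoplus_{b>a}\Hom(E_b,E_a)$. By induction
on the number of indices, $Z\to ZU$ is an isomorphism on integral homology.
The groups $Z\subset\Lambda$ and $ZU\subset\Gamma$ are normal, have the same
quotient, and act trivially on $R$. The lemma follows on comparing the two
Hochschild--Serre spectral sequences.
\end{proof}

\subsection{Reeder's theorem}
Let $\Phi$ be a flag, let $G_\Phi$ be its stabilizer, and let $U_\Phi$ be the
unipotent radical of $G_\Phi$. Let $\St(\Phi)$ be the tensor product of the
Steinberg modules of the graded pieces of $\Phi$. Choose a splitting
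$E=\bigoplus E_a$ of $\Phi$, so that $G_\Phi=\Lambda U_\Phi$. Reeder
(\cite{Reeder}, Proposition 1.1; see also \cite{APS}, Theorem 2.1) proves
that the product $\St(\Phi)\to\St(E)$ induces an isomorphism of
$G_\Phi$-modules
\begin{equation} \label{Reeder}
\Ind_\Lambda^{G_\Phi}\St(\Phi) \cong \St(E) .
\end{equation}
Note that the iterated residue $\St(E)\to\St(\Phi)$ is a left inverse of this
product.

\begin{proposition} \label{acyclic}
In both the admissible and the generic case, $H_*(G_\Phi,C(T^\Phi))=0$ for
every non-empty flag $\Phi$.
\end{proposition}
\begin{proof}
Consider first the generic case. Choose a basis $e_0,\dots,e_n$ such that the
members of $\Phi$ are $\Span(e_0,\dots,e_{d-1})$, where $d$ runs over a
non-empty set $\delta\subset\{1,\dots,n\}$. The $G_\Phi$-orbit of a flag is
determined by the dimensions of its members and of their intersections with
the members of $\Phi$. Hence the flags in $T^\Phi$ form one orbit for each
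subset $J\subset\{1,\dots,n\}$, represented by the flag with members
$\Span(e_{n+1-j},\dots,e_n)$, $j\in J$. Its stabilizer $\Gamma_J$ in $G_\Phi$
is a triangular group, whose blocks are obtained by cutting the basis just
before the positions in the set
$$
\delta \cup \{ n+1-j \mid j\in J \} .
$$
Fix $d\in\delta$, and put $j_0=n+1-d$. Filter $C(T^\Phi)$ by the number of
members of a flag whose dimension is not $j_0$. The graded pieces are sums,
over subsets $J$ not containing $j_0$, of the two-term complexes
$$
\Z[G_\Phi/\Gamma_{J\cup\{j_0\}}] \to \Z[G_\Phi/\Gamma_J] .
$$
The groups $\Gamma_{J\cup\{j_0\}}\subset\Gamma_J$ have the same diagonal. By
Shapiro's lemma and Lemma \ref{triangular}, these complexes have no
hyperhomology.

In the admissible case, $T^\Phi=T\setminus\Phi$. For $\Psi\subset\Phi$, let
$C^\Psi$ be the quotient of $C(T)$ spanned by the flags containing $\Psi$.
The sequence of complexes
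$$
0 \to C(T\setminus\Phi) \to C^\emptyset \to \bigoplus_{|\Psi|=1} C^\Psi
\to \bigoplus_{|\Psi|=2} C^\Psi \to \dots \to C^\Phi \to 0
$$
is exact, as one checks for each flag separately. The homology of $C^\Psi$ is
$\St(\Psi)$, in degree $n$, and the maps between these groups are residues.
We will show that for each $\Psi\subset\Phi$, the iterated residue induces an
isomorphism
\begin{equation} \label{residue}
H_*(G_\Phi,\St(\Psi)) \to H_*(G_\Phi,\St(\Phi)) .
\end{equation}
All edges of the cube $\Psi\mapsto H_*(G_\Phi,C^\Psi)$ are then isomorphisms,
and since $\Phi$ is not empty, the proposition follows.

Applying \eqref{Reeder} to each graded piece of $\Psi$, we find that the
$G_\Phi$-module $\St(\Psi)$ is induced from the module $\St(\Phi)$ over
$\Lambda U_\Psi$. Shapiro's lemma identifies \eqref{residue} with the map
$$
H_*(\Lambda U_\Psi,\St(\Phi)) \to H_*(\Lambda U_\Phi,\St(\Phi))
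$$
induced by inclusion. Both groups are triangular with diagonal $\Lambda$,
whose centre acts trivially on $\St(\Phi)$, so Lemma \ref{triangular}
applies.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
The pairs whose second flag is empty form a copy of $C(T)$, and we have
inclusions
$$
C(T) \subset D^\gen \subset D .
$$
Filter $D^\gen/C(T)$ and $D/C(T)$ by the length of the second flag. The
graded pieces are sums of shifts of the complexes
$\Ind_{G_\Phi}^GC(T^\Phi)$, with $\Phi$ non-empty. By Proposition
\ref{acyclic}, both inclusions induce isomorphisms on $H_*(G,-)$. By
Proposition \ref{presentation}, the second of these isomorphisms, in degree
$2n$, is the map $A_n^\gen\to A_n$. \qed

\medskip

We record for use in Section 4 what the inclusion $C(T)\subset D$ gives in
degrees at most $2n$.

\begin{corollary} \label{iota}
We have $H_i(G,\St(E))=0$ for $i<n$, and the inclusion $C(T)\subset D$
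induces an isomorphism $\iota:H_n(G,\St(E))\to A_n$.
\end{corollary}

\section{The coproduct and the product}

By Theorem \ref{main}, an operation on $A$ may be defined on generic pairs
alone, provided that it respects the generic relations. In this section, we
check this for the coproduct and for the product.

\subsection{Matrices}
Let $\ell=(\ell_0,\dots,\ell_n)$ be covectors and $v=(v_0,\dots,v_n)$ vectors
of a vector space of any dimension, such that every $\ell_i(v_j)$ is
non-zero. If the matrix $(\ell_i(v_j))$ is invertible, let $\<\ell;v\>\in A_n$
be the class of the pair in $\PP(\Span v)$ consisting of the simplex with
facets $\ell_i$ and the simplex with vertices $v_j$. This pair is admissible,
since no face of the first simplex contains a vertex of the second. If the
matrix is singular, put $\<\ell;v\>=0$.

The symbol depends only on the matrix, and is alternating in its rows and in
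its columns. Extend it bilinearly to chains of tuples. Additivity for facets
and for vertices gives
\begin{equation} \label{Stokes}
\<\p\tilde\ell;v\> = 0 \quad\text{and}\quad \<\ell;\p\tilde v\> = 0
\end{equation}
for tuples $\tilde\ell$ and $\tilde v$ of length $n+2$ with non-zero
pairings. The pair of simplices is generic exactly when all minors of the
matrix are non-zero.

\begin{proposition} \label{nu}
Formula \eqref{coproduct} defines a coassociative coproduct on $A$.
\end{proposition}
\begin{proof}
We have $\nu_0(x)=1\otimes x$ and $\nu_n(x)=x\otimes1$, so let $0<k<n$. The
pairs on the right of \eqref{coproduct} are generic, and the formula is
projectively invariant. It is unchanged if we exchange $L$ with $M$, $I$ with
$\bar J$, and the two tensor factors. By Theorem \ref{main} and Proposition
\ref{presentation}, it is therefore enough to verify additivity in the facets
of $L$, with $M$ fixed.

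Let $\ell_i$ be the equations of the facets of $L$, let $u_i$ be the dual
basis, and let $v_j$ be the vertex of $M$ opposite to $M_j$. For $k$-element
subsets $I\subset\{0,\dots,n\}$ and $J\subset\{1,\dots,n\}$, the subspace
$\ker\ell_I=\Span(u_{\bar I})$ maps isomorphically to $E/\Span(v_J)$. Put
$$
y_{I,J} = \bigl\< [u_{\bar I}] , [v_0,v_{\bar J}] \bigr\> \in A_{n-k} ,
$$
computed in this quotient. Here $\bar I$ and $\eps(I)$ refer to
$\{0,\dots,n\}$, while $\bar J$ and $\eps(J)$ refer to $\{1,\dots,n\}$. If
$h$ is a covector which vanishes at no $v_j$, let
$$
\nu_k^h(L;M) = \sum_{I,J} \eps(I)\eps(J)\,
\<\ell_I,h;v_0,v_J\> \otimes y_{I,J} .
$$
For $h=\ell_0$, the terms with $0\in I$ vanish, and we recover
\eqref{coproduct}.

This expression does not depend on $h$. Indeed, by \eqref{Stokes}, the
difference $\<\ell_I,h;v_0,v_J\>-\<\ell_I,h';v_0,v_J\>$ is an alternating sum
of the elements $\<\ell_{I'},h,h';v_0,v_J\>$, where $I'\subset I$ has $k-1$
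elements. In $\nu_k^h-\nu_k^{h'}$, such an element is tensored with
$$
\pm \sum_r (-1)^r y_{I'\cup\{i_r\},J} ,
$$
where $i_0<i_1<\dots$ is the complement of $I'$. This sum vanishes, by
additivity for the vertices $u_{i_r}$ in $E/\Span(v_J)$.

We may thus use the same $h$ in all terms of an additivity relation. Fix $J$
and a subspace $X\subset E^*$ of dimension $k$ which occurs as
$\Span(\ell_I)$. The element $\<\ell_I,h;v_0,v_J\>$ is a linear function of
$[\ell_I]\in\St(X)$, and $y_{I,J}$ is a linear function of
$[\ell_{\bar I}]\in\St(E^*/X)$. These two functions are defined on the
subgroups generated by the classes which occur, and the tensor product of
these subgroups embeds in $\St(X)\otimes\St(E^*/X)$, as all the groups are
torsion-free. Hence $\nu_k^h(L;M)$ is a linear function of the residues
$\res_X[L]$, and is additive in $L$.

It suffices to check coassociativity on generic pairs, where it is the
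calculation of \cite{BGSV}. Either iterated coproduct is the sum of the terms
$$
(M_{J_2},M_{J_3}\mid L_0,L_{I_1};M_0,M_{J_1}) \otimes
(L_{I_1},M_{J_3}\mid L_0,L_{I_2};M_0,M_{J_2}) \otimes
(L_{I_1},L_{I_2}\mid L_0,L_{I_3};M_0,M_{J_3})
$$
over pairs of shuffles $(I_1,I_2,I_3)$ and $(J_1,J_2,J_3)$ of $\{1,\dots,n\}$
with $|I_r|=|J_r|$, each taken with the product of the signs of the two
shuffles.
\end{proof}

\subsection{Prisms}
Let $\<\ell;v\>$ and $\<\ell';v'\>$ be generic pairs in $\PP(E)$ and
$\PP(E')$, of dimensions $n$ and $n'$. Denote by $v\times v'$ the
Eilenberg--Zilber product of the two tuples, that is, the signed sum over
shuffles of tuples of vectors $(v_i,v'_j)\in E\oplus E'$. If the vertices are
scaled so that $\ell_0(v_i)=\ell'_0(v'_j)=1$, this is the usual triangulation
of a product of two simplices in affine space. The prism product of
\cite{BGSV} is
\begin{equation} \label{prism}
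\<\ell;v\>\cdot\<\ell';v'\> =
\<\ell_0,\ell_1,\dots,\ell_n,\ell'_1,\dots,\ell'_{n'};v\times v'\> .
\end{equation}
For completeness, we verify that it is well defined.

\begin{proposition}
Formula \eqref{prism} defines a homomorphism
$A_n\otimes A_{n'}\to A_{n+n'}$.
\end{proposition}
\begin{proof}
The covectors $\ell_0$ and $\ell'_0$ agree on the vectors $(v_i,v'_j)$, so
the right-hand side of \eqref{prism} equals
$\<\ell\cdot\p\ell';v\times v'\>$, where the dot denotes concatenation. We
consider this last expression for arbitrary tuples with non-zero pairings.
By \eqref{Stokes},
$$
\<\ell\cdot\p\ell';c\> = (-1)^n \<\p\ell\cdot\ell';c\> .
$$
It follows that this element vanishes if $\ell$ or $\ell'$ is dependent or is
replaced by a boundary. It also vanishes if $c$ is a boundary, or a tuple
whose projection to $E$ or to $E'$ does not span. In particular,
$\<\ell\cdot\p\ell';v\times v'\>=0$ if $v$ or $v'$ is dependent. The identity
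$$
\p\tilde v\times v' = \p(\tilde v\times v') \pm \tilde v\times\p v'
$$
shows that it is additive in the vertices $v$, and the same holds for $v'$.
Additivity for a tuple with two adjacent proportional entries shows that it
does not depend on the scaling of the vertices. Now apply Proposition
\ref{presentation}, with facets for the first simplex and vertices for the
second, together with Theorem \ref{main}.
\end{proof}

\section{The Hopf algebra $A$}

In this section, we prove that $\nu$ is multiplicative. We do this by
constructing a surjection to $A$ from a ring in which the corresponding
statement follows from \eqref{Mackey}.

\subsection{Homology with Steinberg coefficients}
Let $V=F^m$, let $\CF$ be a free resolution of $\Z$ over $\GL(V)$, and put
$$
\CB_m = \St(V^*)\otimes_{\GL(V)}\CF , \qquad H_{m,i} = H_i(\CB_m) .
$$
We call $m$ the rank and $i$ the degree. The cross product, the block sum of
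matrices and the concatenation of bases make $H=\bigoplus H_{m,i}$ into an
associative ring, in which $zz'=(-1)^{mm'+ii'}z'z$. They also define a
product on $\bigoplus H_*(\CB_k\otimes\CB_l)$, where we insert the same sign
whenever one factor is moved past another.

The sum of the residues along the $k$-dimensional subspaces $X\subset V^*$
maps $\St(V^*)$ to the module induced from $\St(X)\otimes\St(V^*/X)$.
Applying Shapiro's lemma, and projecting the stabilizer of $X$ to its Levi
quotient, we obtain maps
$$
\Delta_k : H_*(\CB_m) \to H_*(\CB_k\otimes\CB_{m-k}) .
$$
Their sum $\Delta$ satisfies
\begin{equation} \label{bialgebra}
\Delta(zz') = \Delta(z)\Delta(z') .
\end{equation}
Indeed, by \eqref{Mackey}, only subspaces $X_1\oplus X_2$ contribute to the
left-hand side. They form one orbit of $\GL(V)\times\GL(V')$ for each pair of
dimensions, whose stabilizer is the product of the stabilizers of $X_1$ and
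$X_2$, and this orbit contributes the corresponding term on the right.

This is the construction used by Ash, Miller and Patzt \cite{AMP} for
$\GL_m(\Z)$. Over $\C$, the maps $\res_X$ are Poincar\'e residues of
logarithmic forms, and their use as structure maps is parallel to Getzler's
definition of the gravity operad \cite{Getzler}.

\begin{lemma} \label{s}
Let $s$ be the generator of $H_{1,0}=\Z$. For $n>0$, multiplication by $s$
maps $H_{n,n}$ onto $H_{n+1,n}$.
\end{lemma}
\begin{proof}
Let $d:H_{m,i}\to H_{m-1,i}$ be the composition of $\Delta_1$ with the
augmentation $\CB_1\to\Z$. By \eqref{bialgebra}, $d(sz)=z-s\,dz$. If
$z\in H_{n+1,n}$, then $sz$ lies in $H_{n+2,n}$, which vanishes by Corollary
\ref{iota}. Hence $z=s\,dz$.
\end{proof}

\subsection{Polytopes avoiding the origin}
Let $\dim V=n$. We regard $V$ as the affine hyperplane $\ell_0=1$ in
$E=F\oplus V$, where $\ell_0$ is the first coordinate. Formula \eqref{beta}
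defines a chain map from tuples of points of $V$ to flags of affine subspaces
of $V$, where we allow $V$ itself as a member. Let $\Pi(V)$ be its image, now
unaugmented and graded by dimension. The group $\Pi_j(V)$ is a direct sum
over the $j$-dimensional affine subspaces $Y$. The summand for $Y$ is the
subgroup of the Steinberg module of $\Span(Y)\subset E$ generated by the
simplices $[v_0,\dots,v_j]$ with vertices in $Y$.

The shuffle product of flags gives a chain map
$\Pi(V)\otimes\Pi(V')\to\Pi(V\oplus V')$, which takes $[v]\otimes[v']$ to
$[v\times v']$. To see this, argue by induction on the dimension: both chains
consist of flags with the same last member, and in positive dimension such a
chain is determined by its boundary.

Let $\Pi^0(V)\subset\Pi(V)$ be the subcomplex of chains in which no member of
any flag, except $V$ itself, contains the origin. The product preserves these
subcomplexes.

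\begin{lemma} \label{resolution}
The complex $\Pi^0(V)$ is a resolution of $\Z$, lying in degrees
$0,\dots,n$.
\end{lemma}
\begin{proof}
This is clear if $n=0$. Otherwise, the differential is injective in degree
$n$. A reduced cycle of degree less than $n$ is a combination of simplices
whose vertices are linearly independent in $V$. Choose a point $w$ outside
the affine spans of these simplices, and outside the linear span of any $n-1$
or fewer of their vertices. Forming the cone with vertex $w$ is a case of the
product of Steinberg modules, so it is well defined on the chains in
question. The cone on our cycle lies in $\Pi^0(V)$, and bounds it.
\end{proof}

Resolutions of this kind go back to Lusztig \cite{Lusztig}.

\subsection{The map $\theta$}
If $\om\in\St(V^*)$, every face of $[\ell_0]\om\in\St(E^*)$ passes through
the origin of $V$ or lies at infinity. Hence it forms an admissible pair with
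every $\sigma\in\Pi^0_n(V)$. We abbreviate $\<[\ell_0]\om,\sigma\>$ to
$\<\om,\sigma\>$; this pairing is invariant under $\GL(V)$.

By Lemma \ref{resolution}, there is an equivariant chain map
$f:\CF\to\Pi^0(V)$ over $\Z$, unique up to homotopy. The formula
$$
\theta(\om\otimes x) = \<\om,f(x)\> , \qquad x\in\CF_n ,
$$
defines a cocycle on $\CB_n$, whose class does not depend on $f$. We extend
it by zero to the other degrees, and obtain maps
$$
\theta : H \to A \quad\text{and}\quad
\theta\otimes\theta : H_*(\CB_k\otimes\CB_l) \to A_k\otimes A_l .
$$

There is a resolution on which $f$ is explicit. Let $\CN$ be the complex
spanned by the tuples of elements of $\GL(V)\times V$ whose components in $V$
satisfy the following condition:
\begin{itemize}
\item[$(\ast)$] any $n+1$ or fewer are affinely independent, and any $n$ or
fewer are linearly independent.
\end{itemize}
Coning with a general point shows that $\CN$ is a resolution of $\Z$. The
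components in $\GL(V)$ serve only to make it free, and we omit them from the
notation. On $\CN$, we may take $f(v_0,\dots,v_j)=[v_0,\dots,v_j]$.

\begin{lemma} \label{generic}
Let $\ell^r$ be finitely many bases of $V^*$, and let $x_r\in\CF_n$. There is
an equivariant chain map $\phi:\CF\to\CN$ over $\Z$ such that
$\<\ell_0,\ell^r;v\>$ is a generic pair for every tuple $v$ occurring in
$\phi(x_r)$.
\end{lemma}
\begin{proof}
The $x_r$ lie in a subcomplex generated by finitely many basis elements $x$,
of degree at most $n$. Choose a point $w_x\in V$ for each of these, and
define $\phi(x)$ inductively as the cone on $\phi(\p x)$ with vertex
$(1,w_x)$; in degree $0$, it is this vertex. Each tuple which occurs has the
form $(g_0w_{y_0},\dots,g_jw_{y_j})$, where the $g_i\in\GL(V)$ do not depend
on our choices, and the basis elements $y_i$ have distinct degrees. As the
$w_x$ vary, such a tuple ranges over all of $V^{j+1}$. Thus $(\ast)$ and the
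required genericity are finitely many non-empty Zariski open conditions on
the $w_x$, and can be satisfied simultaneously. Finally, extend $\phi$ to the
remaining basis elements using the acyclicity of $\CN$.
\end{proof}

\begin{proposition} \label{product}
The maps $\theta$ and $\theta\otimes\theta$ are multiplicative, and $\theta$
is surjective.
\end{proposition}
\begin{proof}
On a product of classes of ranks $n$ and $n'$, we may compute $\theta$ by
means of the chain map
$f\times f':\CF\otimes\CF'\to\Pi^0(V\oplus V')$. In total degree $n+n'$, it
vanishes except on $\CF_n\otimes\CF'_{n'}$, where it gives
$$
(\om\otimes x)\otimes(\om'\otimes x') \mapsto
\<\om\om',f(x)\times f'(x')\> .
$$
By Lemma \ref{generic}, we may choose $f$ and $f'$ so that $\<\om,f(x)\>$ and
$\<\om',f'(x')\>$ are sums of generic pairs, for each of the finitely many
terms in two given cycles. The right-hand side is then their product, by
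\eqref{prism}. The same argument, applied in each tensor factor, proves that
$\theta\otimes\theta$ is multiplicative. No sign appears, since rank and
degree are equal in every factor which contributes.

For surjectivity, consider the augmented complex
$$
\Pi^0_{n-1}(V) \to \dots \to \Pi^0_0(V) \to \Z ,
$$
which is a subcomplex of $C(T)$. Its tensor product with $[\ell_0]\St(V^*)$
is a $\GL(V)$-invariant subcomplex of $D$. The bottom term of this subcomplex
lies in $C(T)\subset D$, and its only homology is
$\St(V^*)\otimes\Pi^0_n(V)\subset\CP$. The inclusion of the bottom term
induces a map
$$
H_n(\GL(V),\St(V^*)) \to H_0(\GL(V),\St(V^*)\otimes\Pi^0_n(V)) .
$$
Up to sign, this is the iterated connecting homomorphism of the resolution
$\St(V^*)\otimes\Pi^0(V)$, that is, the map induced by $f$. Therefore
$\theta(z)=\pm\iota(sz)$ for $z\in H_{n,n}$, and we conclude by Corollary
\ref{iota} and Lemma \ref{s}.
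\end{proof}

It remains to compare the two coproducts. The point is that the sum over $J$
in \eqref{coproduct} is a geometric form of the cap product.

\begin{proposition} \label{cap}
We have $\nu\circ\theta=(\theta\otimes\theta)\circ\Delta$.
\end{proposition}
\begin{proof}
Fix $0<k<n$ and a subspace $X\subset V^*$ of dimension $k$. Let $K\subset V$
be its annihilator, $\Gamma\subset\GL(V)$ its stabilizer, and $p:V\to V/K$
the projection. Thus $X=(V/K)^*$ and $V^*/X=K^*$. Let $\CN^K\subset\CN$ be
spanned by the tuples whose images in $V/K$ satisfy $(\ast)$, with $k$ in
place of $n$. By coning, this is a free resolution of $\Z$ over $\Gamma$. The
formula
$$
\alpha(\om'\otimes(v_0,\dots,v_k)) = \<\om',[pv_0,\dots,pv_k]\> \in A_k
$$
defines a $\Gamma$-invariant cocycle on $\St(X)\otimes\CN^K$, which
represents the pullback of $\theta$ from $\GL(V/K)$.

Let $v=(v_0,\dots,v_j)$ be a tuple in $\CN^K$, with $k\le j\le n$. For each
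$k$-element subset $J\subset\{0,\dots,j\}$ and each $i\notin J$, the affine
span of $v_J$ and $v_i$ meets $K$ in a single point. Let $\tau_J$ be the
simplex with these points as vertices, in the order of the indices $i$. It
spans the intersection of $K$ with the affine span of $v$, and its facets are
cut out by the barycentric coordinates $m_i$ of $v$, for $i\notin J$. By
$(\ast)$, it lies in $\Pi^0_{j-k}(K)$.

For fixed $\om'$, the values of $\alpha$ on the subtuples of $v$ form an
alternating cocycle on the simplex $\{0,\dots,j\}$. Write it as the
coboundary of an alternating cochain $\gamma$, and put
$$
\Theta(\om'\otimes v) = (-1)^k \sum_J \eps(J)\,\gamma(J)\otimes\tau_J
\in A_k\otimes\Pi^0_{j-k}(K) ,
$$
where $\eps(J)$ refers to $\{0,\dots,j\}$. This does not depend on $\gamma$.
Indeed, two choices differ by the coboundary of a cochain $\eta$ of the
augmented complex. For $|J'|=k-1$, the value $\eta(J')$ is tensored with the
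alternating sum of the simplices $\tau_{J'\cup\{i\}}$, and this vanishes by
additivity for the facets $m_i$, $i\notin J'$.

The map $\Theta$ is $\Gamma$-equivariant, and has three further properties.
\begin{enumerate}
\item If $j>k$, then $\p\Theta=(-1)^k\Theta\p$. To see this, use the
restrictions of one cochain $\gamma$ on all faces of $v$. Omitting from
$\tau_J$ the vertex indexed by $i$ gives the simplex $\tau_J$ of the $i$th
face of $v$, and the sign $(-1)^k$ comes from moving $i$ past $J$.
\item If $j=k$, the augmentation of $\Theta(\om'\otimes v)$ is
$\alpha(\om'\otimes v)$.
\item If $\<\ell_0,\ell_1,\dots,\ell_n;v\>$ is a generic pair and
$X=\Span(\ell_I)$, then the sum over $J$ of the terms of \eqref{coproduct}
indexed by $(I,J)$ equals
$\eps(I)\bigl\<[\ell_{\bar I}],\Theta([\ell_I]\otimes v)\bigr\>$.
\end{enumerate}
The last two follow on taking $\gamma(J)=\alpha(\om'\otimes(v_0,v_J))$ for
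$0\notin J$, and $\gamma(J)=0$ for $0\in J$.

Now choose an equivariant chain map $g:\CN^K\to\Pi^0(K)$ over $\Z$. The cap
product
$$
\Theta'(\om'\otimes v) =
\alpha(\om'\otimes(v_0,\dots,v_k)) \otimes g(v_k,\dots,v_j)
$$
also has properties (1) and (2). The $\Gamma$-modules $\St(X)\otimes\CN^K_j$
are free. The complex $A_k\otimes\Pi^0(K)$ is a resolution of $A_k$, since
$\Pi^0(K)$ consists of free abelian groups. We may therefore construct an
equivariant homotopy $h$ between $\Theta$ and $\Theta'$, by induction on $j$.
As the resolution ends in degree $n-k$, we have $\Theta-\Theta'=h\p$ for
$j=n$. Consequently, the two cochains
$$
\om'\otimes\om''\otimes v \mapsto \<\om'',\Theta(\om'\otimes v)\>
\quad\text{and}\quad
\om'\otimes\om''\otimes v \mapsto \<\om'',\Theta'(\om'\otimes v)\>
$$
agree on the $n$-cycles of
$\bigl(\St(X)\otimes\St(K^*)\bigr)\otimes_\Gamma\CN^K$.

Let $z\in H_{n,n}$. By Lemma \ref{generic}, it is represented by a cycle
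$\sum\pm[\ell^r]\otimes v^r$, with $v^r\in\CN_n$, in which every pair
$\<\ell_0,\ell^r;v^r\>$ is generic. Take its residues along all
$k$-dimensional subspaces, and move each of these subspaces to $X$ by an
element of $\GL(V)$. The result is a cycle for $\Gamma$, whose class projects
to $\Delta_k(z)$, and whose tuples lie in $\CN^K$ by genericity. By (3), the
first of our two cochains takes the value $\nu_k\theta(z)$ on this cycle. The
second is the Alexander--Whitney formula for the cross product of the two
cocycles $\theta$, so it takes the value $(\theta\otimes\theta)\Delta_k(z)$.
\end{proof}

\subsection{Proof of Theorem \ref{Hopf}}
The coproduct exists and is coassociative by Proposition \ref{nu}, and it is
unique by Theorem \ref{main}. By Proposition \ref{product}, $A$ is a quotient
of the commutative associative ring $\bigoplus H_{n,n}$. If $z$ and $z'$ lie
in this ring, then Propositions \ref{product} and \ref{cap}, together with
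\eqref{bialgebra}, give
$$
\nu(\theta z\cdot\theta z') = (\theta\otimes\theta)\Delta(zz')
= (\theta\otimes\theta)(\Delta z\cdot\Delta z')
= \nu(\theta z)\cdot\nu(\theta z') .
$$
Thus $A$ is a graded bialgebra. Since $A_0=\Z$, it has an antipode. \qed

\end{document}
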